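\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fol}{Fol}

\begin{document}

\title{Equidistribution of word spheres in arbitrary homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spheres in any Cayley graph of a finitely generated acylindrically hyperbolic group equidistribute, with no averaging over the radius, along every dense orbit in a connected finite volume homogeneous space of any Lie group, provided the Zariski closure in the adjoint representation is semisimple. Along all other orbits, the spherical averages converge in residue classes.
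\end{abstract}

\maketitle

\section{Introduction}

Pointwise ergodic theorems for spheres in free groups were proved by Nevo--Stein \cite{NS} and Bufetov \cite{Buf}. For an arbitrary word metric on a hyperbolic group, Bufetov--Khristoforov--Klimenko \cite{BKK} and Pollicott--Sharp \cite{PS} obtained almost everywhere convergence after a second average over the radius.

The objects in question are the following. Let $\Gamma$ be a group acting on a space $X$, let $S$ be a finite symmetric generating set, and let $S_n$ be the set of elements of word length $n$. For $x\in X$ put
\[
\sigma_n^x:=\frac1{\#S_n}\sum_{w\in S_n}\delta_{w^{-1}x}=\frac1{\#S_n}\sum_{w\in S_n}\delta_{wx}.
\]
When $\Gamma$ is hyperbolic and $X$ is homogeneous, Gekhtman--Taylor--Tiozzo \cite{GTT} identified the limit of the Ces\`aro averages $\frac1N\sum_{n\le N}\sigma_n^x$ for individual points $x$, and asked for which representations the Ces\`aro average can be removed. In this paper we show that it can be removed for all of them. We also enlarge both the class of groups and the class of representations.

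\smallskip
Let $G$ be a real Lie group, $\Lambda<G$ a lattice and $X=G/\Lambda$. A closed set $Y\subset X$ is a \emph{finite volume homogeneous subspace} if its stabilizer $G_Y$ acts transitively on it and preserves a probability measure, which we denote by $\nu_Y$. Benoist--Quint \cite{BQ1,BQ2,BQ3} proved that orbit closures are of this form, and that random walks equidistribute in them in the Ces\`aro sense, when the acting group has Zariski closure in $\mathrm{GL}(\mf g)$ which is Zariski connected, semisimple and without compact factors. They too asked whether the average is needed \cite[Question 3]{BQ4}. For random walks it was removed on tori in \cite{BFLM,HdS}, by B\'enard \cite{B} when two convolution powers are not mutually singular, and by B\'enard--He \cite{BH} for Zariski dense walks when $G$ is simple. The walks which arise from spheres fail the hypothesis of \cite{B}, as noted in \cite{GTT}. Moreover, they have to be observed at a fixed word length, not after a fixed number of steps.

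Our first result answers the question of \cite{GTT}. Convergence of measures is always weak-$*$.

\begin{theorem}\label{th:main}
Let $G$ be a connected semisimple real Lie group without compact factors and $\Lambda$ an irreducible lattice. Let $\Gamma$ be a hyperbolic group with any finite generating set, and let $\rho\colon\Gamma\to G$ have Ad-Zariski dense image. Then $\sigma_n^x\to\nu_X$ for every $x\in X$ with infinite orbit.
\end{theorem}

Neither the semisimplicity of $G$ nor the Zariski density of $\Gamma$ is needed, and hyperbolicity can be weakened to acylindrical hyperbolicity \cite{Osin}. The general statement is as follows.

\begin{theorem}\label{th:general}
Let $\Gamma$ be a group with a finite generating set $S$. Suppose that $\Gamma$ is acylindrically hyperbolic, or that it has exponential growth and $(\Gamma,S)$ has a thick geodesic combing in the sense of \cite{GTT}. Let $G$ be any real Lie group, $\Lambda<G$ a lattice, and $\rho\colon\Gamma\to G$ a representation. Suppose that the Zariski closure $H$ of $\Ad\rho(\Gamma)$ is semisimple, or more generally that its identity component is an almost direct product of a semisimple group and a compact torus. Then the following hold for every $x\in X$.
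\begin{enumerate}
\item There are $p\ge1$ and a probability measure $\nu_x$, invariant under a finite index subgroup of $\Gamma$, such that for each $r$ the sequence $(\sigma^x_{pn+r})_n$ converges to a convex combination of the $\Gamma$-translates of $\nu_x$.
\item If $Y=\overline{\Gamma x}$ is a connected finite volume homogeneous subspace, then
\[
\sigma_n^x\longrightarrow\nu_Y .
\]
In particular, if $X$ is connected then every dense orbit equidistributes.
\end{enumerate}
\end{theorem}

Theorems 1.2 and 1.3 of \cite{GTT} assume that $H$ is Zariski connected and semisimple without compact factors, and that $Y$ is connected. In that case $Y$ is homogeneous by \cite{BQ3}, so item (2) removes the Ces\`aro average from them. Theorem \ref{th:general} applies, for every finite generating set, to non-elementary hyperbolic and relatively hyperbolic groups, to mapping class groups of closed hyperbolic surfaces, and to $\mathrm{Out}(F_n)$ for $n\ge2$. The actions it covers include:
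\begin{itemize}
\item non-elementary finitely generated Fuchsian groups acting on the frame bundle of a finite volume hyperbolic $3$--manifold;
\item diagonal actions on products $X\times\dots\times X$, which govern the joint distribution of $(wx_1,\dots,wx_k)$;
\item actions on tori and nilmanifolds by affine maps whose linear parts have semisimple Zariski closure, with no irreducibility assumption (compare \cite[Theorem 1.4]{GTT}).
\end{itemize}

None of the features of the statement can simply be dropped. Residue classes are needed in (1), as one sees by letting $F_2$ act on two points through the parity of the length. Some hypothesis on $\Gamma$ is needed: for $F_2\times F_3$ with its standard generators, a definite proportion of $S_n$ lies in $F_3$, so $\sigma_n^x$ keeps an atom at $x$ whenever $\rho$ factors through $F_2$. Finally, $H$ cannot be allowed a noncompact central torus: if $F_2$ acts on $\mathrm{SL}_2(\R)/\mathrm{SL}_2(\Z)$ through an infinite cyclic diagonal group, all the mass escapes along the orbit of the identity coset.

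Our method gives no rate of convergence, and we do not settle the following.

\begin{question}
Does Theorem \ref{th:general} hold when $H$ is allowed a unipotent radical? Does Theorem \ref{th:main} hold for every finitely generated Ad-Zariski dense subgroup of $G$?
\end{question}

The proof has two independent parts. In Sections \ref{sec:words} and \ref{sec:loops} we write spheres in terms of products of independent loops with prescribed total length; the passage to loops follows \cite{GTT}. In Sections \ref{sec:walks}--\ref{sec:haar} we show that such products equidistribute. Their limits are not known in advance to be stationary, so the classification of stationary measures does not apply. Instead we rerun the exponential drift argument of \cite{BQ1,BQ2}, whose overall scheme we follow. The main change is that we compare a word $gg'$ with its rotation $g'g$. The two have exactly the same length and nearly the same norm in every representation, which keeps the radius fixed and replaces the local limit theorem used in \cite{BQ2}. Section \ref{sec:general} deals with compact factors and assembles the proof.

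Throughout, $C$ and $c$ are positive constants which may change from line to line.

\section{Renewal structure of geodesic words}\label{sec:words}

For a word $w$ in $S$, or a path in the Cayley graph, we write $|w|$ for its length, $\overline w$ for the element it spells, and $w_0,w_1,\dots$ for its vertices. Let $B_r$ be the ball of radius $r$ in $\Gamma$. Order $S$, and call the lexicographically first geodesic word for an element its \emph{normal form}. The set $\mc L$ of normal forms is closed under taking subwords. Let $\lambda=\lim(\#S_n)^{1/n}>1$, so that $\#S_n\ge\lambda^n$. The \emph{weight} of $w$ is $\lambda^{-|w|}$.

\begin{proposition}\label{prop:structure}
Let $(\Gamma,S)$ be as in Theorem \ref{th:general} and let $N$ be a normal subgroup of finite index. There are finitely many triples $(P_v,E_v,Q_v)$ of sets of words with the following properties.
\begin{enumerate}
\item The words $u\,b_1\cdots b_k\,u'$ with $u\in P_v$, $k\ge0$, $b_i\in E_v$, $u'\in Q_v$ are normal forms, and they are distinct for distinct choices of $v$ and of the factors. The remaining normal forms have finite total weight, and so do $P_v$ and $Q_v$.
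\item The weights form a probability measure on $E_v$ for which $|b|$ has an exponential moment, and $\overline b\in N$ for all $b\in E_v$.
\item The group $\Gamma_v=\langle\overline b:b\in E_v\rangle$ has finite index in $\Gamma$. The group $\Delta_v=\langle(\overline b,|b|):b\in E_v\rangle<\Gamma\times\Z$ contains $(1,q)$ for some $q\ge1$.
\end{enumerate}
\end{proposition}

Until the end of Section \ref{sec:loops}, where we return to combings, $\Gamma$ is acylindrically hyperbolic. The construction combines Cannon's cone types \cite{Can} with the cut points of Ornstein--Zernike theory \cite{CIV}. Lemma \ref{lem:overlap} is a form of geometric separation, as in Sisto \cite{Sisto}, and Lemma \ref{lem:growth} uses the extension technique of Yang \cite{Yang}. Growth gaps for arbitrary word metrics on these groups were proved by Ding--Yang \cite{DY}; we give a direct proof of the one we need.

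\subsubsection*{Overlaps in a tree}
By \cite{Bal}, $\Gamma$ has a non-elementary acylindrical action on a quasi-tree $Z$, and by \cite{Kerr} there is a $(1,C)$-quasi-isometry from $Z$ to a tree $T$. Fix $o\in Z$ and put $\|g\|=d_Z(o,go)$. After rescaling $Z$ and $T$, we obtain a $1$-Lipschitz map $\psi$ from the Cayley graph to $T$ such that
\[
d(g,g'):=d_T(\psi g,\psi g')\qquad\text{satisfies}\qquad \big|d(g,g')-\|g^{-1}g'\|\big|\le C_0 .
\]
Two paths \emph{share} a segment of $T$ if both of their $\psi$-images contain it.

\begin{lemma}\label{lem:overlap}
\begin{enumerate}
\item There is $R$ such that, for every $k$, two paths of length at most $k$ which share a segment of length $R$ are at word distance bounded in terms of $k$.
\item For $\epsilon>0$ there is an integer $K(\epsilon)$ such that two paths of total length $n$ which share a segment of length at least $\max(\epsilon n,K(\epsilon))$ have vertices at word distance at most $K(\epsilon)$.
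\end{enumerate}
\end{lemma}

\begin{proof}
(1) Passing to subpaths and shortening the segment by $2$, we may assume that it lies on the tree geodesic between the endpoints of each path. Write these endpoints as $g,gs$ and $g',g's'$, with $s,s'\in B_k$. The length of the overlap is determined by the mutual distances of the four points. Hence $g[o,so]$ and $g'[o,s'o]$ stay $C$-close in $Z$ along a length $R-C$, where $C$ does not depend on $R$ or $k$. So $g^{-1}g'$ moves two points of $[o,s'o]$ at distance $R-C$ to within $C$ of two points of $[o,so]$. If $R$ is large, acylindricity leaves finitely many such elements for each $s,s'$.

(2) The segment contains at least $\epsilon n/2R$ consecutive pieces of length $R$, and each path traverses them during disjoint time intervals. Some piece is therefore traversed by both paths in time at most $2R/\epsilon$, and (1) applies.
\end{proof}

\begin{lemma}\label{lem:growth}
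There is $C_1\ge1$ such that $\#S_n\le C_1\lambda^n$ for all $n$, and $\sum_{\|g\|<r}\lambda^{-|g|}\le C_1r$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Let $F$ consist of high powers of three independent loxodromic elements. Given $g,g'$, there is $f\in F$ for which neither $g^{-1}o$ and $fo$, nor $f^{-1}o$ and $g'o$, have large Gromov product at $o$. If the powers are high enough, hyperbolicity gives
\[
\|gfg'\|\ge\|g\|+\|g'\|+R+3C_0+1 .
\]
Suppose $r\le\|g\|<r+1$. Then any path from $g$ to $gf$ covers the part of $[\psi(1),\psi(gfg')]$ between distances $r+1+C_0$ and $r+1+C_0+R$ from $\psi(1)$. By Lemma \ref{lem:overlap}(1), for fixed $r$ the map $(g,g')\mapsto gfg'$ has fibres of size bounded independently of $r$. For $\lambda<s<2\lambda$ it follows that
\[
\Big(\sum_{r\le\|g\|<r+1}s^{-|g|}\Big)\sum_{g'\in\Gamma}s^{-|g'|}\le C\sum_{g'\in\Gamma}s^{-|g'|}<\infty .
\]
Dividing and letting $s\to\lambda$ gives the second claim. In particular $a_n=\lambda^{-n}\#S_n$ satisfies $\sum_{k\le n}a_k\le C(n+1)$. Since $a_n\le a_ka_{n-k}$, we have $2\sqrt{a_n}\le a_k+a_{n-k}$, and averaging over $k$ gives $a_n\le C^2$.
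\end{proof}

We say that a path $w$ is \emph{$(\kappa,A)$-straight at $i$} if $d(w_j,w_k)\ge\kappa(k-j)-A$ whenever $j\le i\le k$.

\begin{lemma}\label{lem:straight}
Let $0<\kappa<1$ and $A\ge0$.
\begin{enumerate}
\item There is $K=K(\kappa,A)$ such that, if $w$ is $(\kappa,A)$-straight at $i$, every geodesic joining the endpoints of $w$ passes within word distance $K$ of $w_i$.
\item Let $K_0=K(\kappa/8)$. For every $W$ there is $A'$ with the following property. If $d(w_i,w_j)\ge\kappa|i-j|-A$ for all $j$, then either $w$ is $(\kappa,A')$-straight at $i$, or there are $j,k$ with $i-j,\,k-i\in[W,A']$ and $|w_j^{-1}w_k|\le K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K_1=K(\kappa/5)$, and let $j\le i\le k$ be the indices closest to $i$ for which $w_j$ and $w_k$ are within $K_1$ of the geodesic. The corresponding piece of the geodesic has length at most $k-j+2K_1$. It shares a segment of length $\kappa(k-j)-A-2K_1-4$ with the path $w_{j+1},\dots,w_{k-1}$, and stays at distance more than $K_1$ from it. Lemma \ref{lem:overlap}(2) now bounds $k-j$.

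(2) Let $r\ge2W$ be a large even integer. If the two halves of $w$ share no segment of length $r$ issuing from $\psi(w_i)$, then $w$ is $(\kappa,2A+2r)$-straight at $i$. Otherwise the outer half of such a segment is shared by the two subpaths on which $r/2\le|j-i|\le2r/\kappa$, and Lemma \ref{lem:overlap}(2) applies to them.
\end{proof}

\subsubsection*{Cuts}
Fix $\kappa>0$ with $2C_1(8C_1\kappa)^{1/4}\le1/2$. A word $w$ of length $J$ is \emph{slow} if $\|\overline w\|<4\kappa J$, and \emph{fast} otherwise. We choose $J\ge C_0/\kappa$ such that:
\begin{itemize}
\item the slow normal forms of length $J$ have total weight at most $8C_1\kappa$;
\item two subpaths of length $J$ of a geodesic, with no common edge, share no segment of length $\kappa J/8$.
\end{itemize}
By Lemma \ref{lem:growth}, the first condition holds for some $J$ in every interval $(M,2M]$ with $M$ large. The second holds for all large $J$: delete the last $K(\kappa/32)+1$ edges of the earlier subpath and apply Lemma \ref{lem:overlap}(2).

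Divide a word from the left into \emph{blocks} of length $J$, ignoring the remainder. A block boundary, possibly the first or the last, is a \emph{cut} if every nonempty run of blocks which begins or ends there has more fast blocks than slow ones. Thus the junction of $uu'$ is a cut exactly when the end of $u$ is a cut of $u$ and the beginning of $u'$ is a cut of $u'$. In that case the cuts of $uu'$ are those of $u$ together with those of $u'$.

\begin{lemma}\label{lem:cuts}
A geodesic is $(\kappa,4J)$-straight at each of its cuts. The normal forms of length $n$ with at most two cuts have total weight at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
Take $m$ consecutive blocks of a geodesic, and let $I_1,\dots,I_m$ be the segments of $T$ joining the images of their endpoints. Build the segment between the two ends by appending one $I_i$ at a time. The current segment is tiled by pieces of earlier $I_j$. Appending $I_i$ cancels some tiles entirely and at most one partly, and creates at most one tile. So there are at most $2m$ cancellations, each of length at most $\kappa J/8$, and the final length is at least $\sum|I_i|-\kappa Jm/2$. If at least half of the blocks are fast, this is at least $\kappa Jm$. Allowing for incomplete blocks gives the first claim.

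The boundaries which fail to be cuts because of a run to their right can be covered greedily by disjoint runs, each at least half slow. The same is true on the left. Hence a word with $m$ blocks and at most two cuts has at least $(m-1)/4$ slow blocks. Such normal forms have total weight at most $C\,2^mC_1^m(8C_1\kappa)^{(m-1)/4}\le C2^{-m}$.
\end{proof}

For $u\in\mc L$ ending at a cut, let $\Fol(u)$ be the set of words $w$ which begin at a cut and satisfy $uw\in\mc L$.

\begin{lemma}\label{lem:finite}
There are only finitely many sets $\Fol(u)$.
\end{lemma}

\begin{proof}
Take $A'$ from Lemma \ref{lem:straight}(2) with $A=4J$ and $W=K_0+1$, and let $K=K(\kappa,A')$. The \emph{type} of $u$ records its last $A'$ letters (all of them if there are fewer). It also records, for each $z\in B_{2K}$, the number $|\overline uz|-|u|$ and, if this is zero, whether the normal form of $\overline uz$ precedes $u$. There are finitely many types.

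Suppose that $u$ and $u'$ have the same type, that $w\in\Fol(u')$, and that the normal form $y$ of $\overline{uw}$ is not $uw$. Within $A'$ of the junction $uw$ agrees with $u'w$, so it is geodesic there. By Lemmas \ref{lem:cuts} and \ref{lem:straight}, $y$ passes through $\overline uz$ for some $z\in B_K$. If $|y|<|uw|$, then $|\overline uz|+|z^{-1}\overline w|<|u|+|w|$. The same inequality then holds for $u'$, which is absurd. If $|y|=|uw|$, write $y=y'y''$ with $|y'|=|u|$, so that $\overline{y'}=\overline uz$ with $z\in B_{2K}$. As $y''$ and $w$ are normal forms, $y'\ne u$, and so $y'$ precedes $u$. The normal form of $\overline{u'}z$ followed by $y''$ is then a geodesic word for $\overline{u'w}$ which precedes $u'w$. This is again absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}(1) and (2)]
Call a concatenation of blocks a \emph{bridge} if it has exactly two cuts, at its two ends. A word with a cut factors uniquely into a head, a sequence of bridges and a tail, the junctions being its cuts. Form a graph whose vertices are the pairs $(\Fol(u),\overline uN)$, with an edge from the vertex of $u$ to the vertex of $uw$ for each bridge $w\in\Fol(u)$. This is well defined because $\Fol(u)$ and $w$ determine $\Fol(uw)$. The graph has finitely many vertices. Normal forms with a cut correspond bijectively to triples consisting of a head in $\mc L$, a path starting at its vertex, and a tail in the follower set of the last vertex.

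Let $M$ be the matrix of total edge weights. By Lemma \ref{lem:cuts}, heads, tails, bridges and normal forms without cuts have finite total weight, even if $\lambda$ is slightly decreased. On each strongly connected component $M$ has spectral radius at most $1$, since otherwise $\sum s^{-|g|}$ would diverge for some $s>\lambda$. Choose one vertex $v$ in each component of spectral radius $1$, and let $E_v$ be the set of words read along first return loops at $v$. By Perron--Frobenius, $E_v$ has weight $1$ and deleting $v$ lowers the spectral radius of its component. This gives (2).

The loops at $v$ of length at most $n$ have total weight at least $cn$. So no path joins two chosen vertices, as $B_n$ would then have weight at least $cn^2$, against Lemma \ref{lem:growth}. The paths avoiding the chosen vertices have finite total weight. Splitting every other normal form at its first and last visit to a chosen vertex gives (1).
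\end{proof}

\section{Loop groups have finite index}\label{sec:loops}

We now prove Proposition \ref{prop:structure}(3), which takes the place of thickness in \cite{GTT}. A \emph{loop} at $v$ is a concatenation of words of $E_v$, and its \emph{visits} are the junctions and the two ends. All visits are cuts.

A uniformly random loop $a$ of length $n$ is a sequence of independent words of $E_v$, conditioned to have a junction at $n$. By the renewal theorem, this event has probability bounded below when $n$ is a large multiple of the gcd of the lengths. So the following hold with probability tending to $1$.
\begin{itemize}
\item[(T1)] There are at least $cn$ visits. Given $\eta>0$, all but $\eta n$ positions are within $D=D(\eta)$ of a visit.
\item[(T2)] Given a subgroup $\Delta'<\Delta_v$ of infinite index, only $o(n^2)$ pairs of visits $i<j$ satisfy $(a_i^{-1}a_j,j-i)\in\Delta'$.
\end{itemize}
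Here (T1) is the law of large numbers. For (T2), note that $\ell^2(\Delta_v/\Delta')$ has no nonzero invariant vector. By the mean ergodic theorem, the probability that $k$ steps of the walk on $\Delta_v$ end in $\Delta'$ tends to $0$ in the Ces\`aro sense, so the expected number of pairs is $o(n^2)$. By Proposition \ref{prop:structure}(1), both properties also hold for the normal form of a uniformly random element of $S_n$, relative to the chosen vertex which it visits.

\begin{proof}[Proof of Proposition \ref{prop:structure}(3)]
Fix $v$ and $g\in\Gamma$. Let $a,a'$ be independent uniform loops of length $n$ at $v$. Let $y$ be the path from $1$ which reads $a$, then the normal form of $g$, then $(a')^{-1}$. Let $w$ be the normal form of $\overline y$.

Apply Lemma \ref{lem:straight}(2) to $y$ at position $n$, with $A=4J+2|g|$. The second alternative gives suffixes $\alpha$ of $a$ and $\alpha'$ of $a'$ with $|\alpha'|\ge W-|g|$ and $\overline\alpha g\overline{\alpha'}^{\,-1}\in B_{K_0}$. Given $\alpha'$ there are at most $\#B_{K_0}$ choices of $\alpha$, and by Lemma \ref{lem:growth} each is a suffix of $a$ with probability at most $C\lambda^{-|\alpha|}$. So this alternative has probability $O_g(\lambda^{-W})$. Fixing $W$ large, we find that $y$ is $(\kappa,O_g(1))$-straight at $n$ with probability at least $1/2$.

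On that event $w$ passes within $O_g(1)$ of $\overline a$. Hence $|w|=2n+O_g(1)$, and $w$ determines $(a,a')$ up to $O_g(1)$ choices. Each pair has probability at most $C\lambda^{-2n}$. For large $n$ we can therefore choose a pair in this event such that $a$, $a'$ and $w$ all satisfy (T1), and satisfy (T2) for any finite list of subgroups given in advance. Let $v'$ be the chosen vertex visited by $w$.

At every visit $i$ of $a$ or $(a')^{-1}$ farther than $O_g(1)$ from $n$, the path $y$ is $(\kappa/2,4J)$-straight. Indeed, intervals within one loop are covered by Lemma \ref{lem:cuts}, and the others are long and are covered by straightness at $n$. So $w$ passes within $K=K(\kappa/2,4J)$ of $y_i$, where $K$ does not depend on $g$. By (T1), for some $D$ independent of $g$, at least $cn$ visits $y_i$ in each half are within $K+D$ of a visit $w_j$. Each half is a geodesic with an endpoint in common with $w$, so $j-i$ takes boundedly many values on it. By the pigeonhole principle there is $z\in B_{K+D}$ such that $y_iz=w_j$, with the same value of $j-i$, for at least $cn$ visits in the first half. There is a similar $z'$ for the second half.

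The increment between two such visits in the first half lies in $\Delta_v\cap z\Delta_{v'}z^{-1}$. By (T2) for $a$ and $w$, the groups $\Delta_v$ and $z\Delta_{v'}z^{-1}$ are commensurable. Likewise $z'\Delta_{v'}z'^{-1}$ is commensurable with $\Delta_v^-=\{(\gamma,-t):(\gamma,t)\in\Delta_v\}$, which is the group generated by the $(\overline b^{\,-1},|b|)$. Comparing a visit in the first half with one in the second gives
\[
g\in\Gamma_v\,z\,\Gamma_{v'}\,z'^{-1}\,\Gamma_v .
\]
By the two commensurabilities, this set is a finite union of left cosets of $\Gamma_v$. The triple $(v',z,z')$ ranges over a finite set independent of $g$, so $\Gamma_v$ has finite index.

Now take $g=1$, so that $z'\in\Gamma_vz\Gamma_{v'}$. Since $\Gamma_v$ normalizes $\Delta_v$ and $\Gamma_{v'}$ normalizes $\Delta_{v'}$, the groups $\Delta_v$ and $\Delta_v^-$ are commensurable. Thus for $b\in E_v$ some power $(\overline b^{\,k},k|b|)$ with $k\ge1$ lies in both, and $(1,2k|b|)\in\Delta_v$.
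\end{proof}

\subsubsection*{Thick combings}
Suppose instead that $\lambda>1$ and that $(\Gamma,S)$ has a thick geodesic combing, whose words we take as normal forms. The combing is almost semisimple \cite[Section 2]{GTT}, so $\#S_n\le C\lambda^n$. Items (1) and (2) follow as above, from the finite graph which records a vertex of the combing and a coset of $N$.

Let $\Sigma\subset\Gamma$ be the semigroup of loops at a chosen vertex $v$. Any loop of the combing at the underlying vertex can be completed to an element of $\Sigma$ by one of finitely many loops. So thickness gives $\Gamma=B\Sigma B$ with $B$ finite, and $\Gamma_v$ has finite index by B.~H.~Neumann's lemma. If $\Delta_v$ met $\{1\}\times\Z$ trivially, length on $\Sigma$ would extend to a homomorphism $\phi\colon\Gamma_v\to\Z$. Let $N'$ be the normal core of $\Gamma_v$. If $\beta s\beta'\in[N',N']$ with $\beta,\beta'\in B$ and $s\in\Sigma$, then $s\beta'\beta\in[N',N']$, so $|s|=-\phi(\beta'\beta)$ is bounded. Thus $[N',N']$ would be finite, contradicting $\lambda>1$.

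\section{Random walks observed at a fixed length}\label{sec:walks}

In the next three sections we work with the following data.
\begin{itemize}
\item A countable set $E$ with a probability measure $\mu$ of full support, and integer lengths $|b|\ge1$ with gcd $1$, an exponential moment, and mean $m$.
\item Elements $g_b\in G$ with $\|\Ad g_b^{\pm1}\|\le e^{C|b|}$. The group $\Gamma$ which they generate is finitely generated, and the Zariski closure $H$ of $\Ad\Gamma$ is Zariski connected, semisimple and without compact factors (possibly trivial).
\item The group $\Delta<G\times\Z$ generated by the $(g_b,|b|)$ contains $(1,q)$ for some $q\ge1$.
\end{itemize}
Let $(\Omega,\PP)=(E,\mu)^{\mathbb N}$, with shift $\theta$. For $\omega=(b_1,b_2,\dots)$ put $\gamma_k(\omega)=g_{b_1}\cdots g_{b_k}$ and $T_k(\omega)=|b_1|+\dots+|b_k|$. Define measures on $G$ by
\[
R_n=\sum_{k\ge0}\PP(\gamma_k\in\cdot\,,\ T_k=n).
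\]
The mass of $R_n$ is at most $1$, and tends to $1/m$ by the renewal theorem.

\begin{theorem}\label{th:renewal}
If $Y=\overline{\Gamma x}$ is connected, then $mR_n*\delta_x\to\nu_Y$.
\end{theorem}

\subsubsection*{Results we use}
Let $L$ be the identity component of the centralizer of $\Gamma$, and $\mf l$ its Lie algebra. We give $X$ a metric coming from a right invariant Riemannian metric on $G$.

\begin{theorem}[Benoist--Quint]\label{th:BQ}
\begin{enumerate}
\item Every $\Gamma$-orbit closure in $X$ is a finite volume homogeneous subspace on which $\Gamma$ acts ergodically \cite[Theorem 1.1]{BQ3}.
\item These subspaces form countably many $L$-orbits \cite[Section 2.1]{BQ3}.
\item For each $x$ there are $a<1$, $C>0$ and a Borel function $u\colon X\to[1,\infty]$, finite at $x$ and with relatively compact sublevel sets, such that $\sum_b\mu(b)u(g_by)\le au(y)+C$ for all $y$ \cite{BQrec}; see also \cite[Section 6]{BQ2}.
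\end{enumerate}
\end{theorem}

As in \cite[Lemma 3.2]{GTT}, item (1) implies:
\begin{equation}\label{eq:open}
\text{if $\Gamma'<\Gamma$ has finite index, then $\overline{\Gamma'x}$ is open and closed in $\overline{\Gamma x}$.}
\end{equation}
Indeed, both are closed submanifolds, and finitely many translates of the first cover the second.

Let $W$ be a nontrivial irreducible $H$-module. The semigroup generated by the $g_b$ acts on it strongly irreducibly, with unbounded image in $\mathrm{SL}(W)$. The first three facts below are classical; see \cite[Chapters 4 and 10]{BQbook}, and also \cite{EM} for (P1).
\begin{itemize}
\item[(P1)] The top Lyapunov exponent on $W$ is positive. For each small $s>0$ there are $C,c$ with $\mathbb E\|\gamma_kw\|^{-s}\le Ce^{-ck}\|w\|^{-s}$ for all $w\neq0$.
\item[(P2)] Stationary measures on the projective space of $W$ give no mass to hyperplanes. For a unit vector $w$, almost surely $\inf_k\|g_{b_k}\cdots g_{b_1}w\|/\|g_{b_k}\cdots g_{b_1}\|>0$. By compactness, this infimum is bounded below in probability uniformly in $w$.
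\item[(P3)] Let $P<H$ be a minimal parabolic subgroup and $W^+$ the highest weight space. There is a Borel map $\xi\colon\Omega\to H/P$, independent of $W$, such that almost surely $\xi(\omega)=g_{b_1}\xi(\theta\omega)$ and every limit point of $\gamma_k/\|\gamma_k\|$ in $\mathrm{End}(W)$ has image $\xi(\omega)W^+$.
\item[(P4)] For independent identically distributed matrices $M_i\in\mathrm{GL}(W)$ with finite second moment, generating a strongly irreducible semigroup which is unbounded in $\mathrm{PGL}(W)$, the variables $\log\|M_k\cdots M_1\|$ satisfy a central limit theorem with positive variance \cite[Theorem 1.1]{BQclt}.
\end{itemize}
Since $\PP(T_k=n)\le e^{-cn}$ for $k\le n/2m$, (P1) and the Cauchy--Schwarz inequality give, for small $s$ and any $H$-module without nonzero fixed vectors,
\begin{equation}\label{eq:expand}
\int\|gw\|^{-s}\,dR_n(g)\le Ce^{-c_sn}\|w\|^{-s}.
\end{equation}

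\subsubsection*{Recurrence}
We view $R_n*\delta_z$ as the law at \emph{time} $n$ of the trajectory which is at $g_{b_k}\cdots g_{b_1}z$ at time $T_k$, and is undefined at other times. By Fatou's lemma we may replace $u$ in Theorem \ref{th:BQ}(3) by its lower semicontinuous envelope. Replacing it further by its square root and using Cauchy--Schwarz, we get $c>0$ and a compact sublevel set $Q$ with
\begin{equation}\label{eq:height}
\sum_b\mu(b)e^{c|b|}u(g_by)\le u(y)+C1_Q(y).
\end{equation}
By optional stopping, the position $z_n$ at time $n$ satisfies
\begin{equation}\label{eq:excursion}
\mathbb E_z\big[u(z_n);\ z_n\text{ is defined and $Q$ is not visited during }(0,n)\big]\le Cu(z)e^{-cn}.
\end{equation}
Summing over the last visit to $Q$ shows that $\int u\,d(R_n*\delta_x)$ is bounded. Hence the set $\mc N$ of limit points of $mR_n*\delta_x$ is a compact set of probability measures, on which $\int u$ is bounded.

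The next lemma is a fixed length version of estimates in \cite[Section 6]{BQ2} and \cite[Theorem B]{BdS}.

\begin{lemma}\label{lem:unstable}
Let $Z$ be a closed $\Gamma$-invariant homogeneous subspace, and let $K\subset L$ and $Q'\subset X$ be compact. There are $s,c,C>0$ and a compact set $K'\subset L$ such that, whenever $\delta(z):=\min(1,\dist(z,K'Z))>0$, $n\ge1$ and $r>0$,
\[
R_n*\delta_z\{y\in Q':\dist(y,KZ)<r\}\le Cr^s\big(1+u(z)\delta(z)^{-s}e^{-cn}\big).
\]
\end{lemma}

\begin{proof}
Translates of $Z$ by $L$ are again invariant and homogeneous. By compactness it suffices to treat, for each such $Z$, one neighbourhood $K$ of the identity, and we may assume $r$ is small. Choose an $H$-invariant complement $\mf l'\oplus\mf w$ to the Lie algebra of $G_Z$, where $\mf l'\subset\mf l$ and $\mf w$ has no nonzero fixed vector. By the tubular neighbourhood theorem there is $r_0$ such that each $y\in Q\cup Q'$ lies in $\exp(l+w)Z$ for at most one pair $(l,w)\in\mf l'\times\mf w$ with $\|l\|,\|w\|<r_0$. If $K$ is small, every point within $r$ of $KZ$ has such a pair with $\|w\|\le Cr$. Put $K'=\exp\{l\in\mf l':\|l\|\le r_0\}$.

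Consider a trajectory which is in the given set at time $n$. Transport its pair backwards, so that $z_j\in\exp(l+w_j)Z$ at all earlier times $j$. Then $\|w_0\|\ge c\,\delta(z)$. Let $j$ be the last time in $(0,n)$ with $z_j\in Q$ and $\|w_j\|\ge r_0$, or $0$ if there is none. Let $j'$ be the next time at which $Q$ is visited, or $n$ if this is earlier. Then $\|w_{j'}\|<r_0$, so $w_{j'}$ is determined by $z_{j'}$. Also $\|w_{j'}\|\ge e^{-C(j'-j)}\|w_j\|$.

Apply \eqref{eq:excursion} between $j$ and $j'$, and \eqref{eq:expand} after $j'$. The pair $(j,j')$ occurs with probability at most
\[
Ce^{-c(j'-j)}\cdot r^se^{Cs(j'-j)}e^{-c_s(n-j')},
\]
multiplied by $u(z)\delta(z)^{-s}$ if $j=0$. Choose $s$ so small that the first exponential dominates the second, and sum over $j<j'\le n$.
\end{proof}

\subsubsection*{Harmonic families}
We now begin the proof of Theorem \ref{th:renewal}. Replacing $X$ by $Y$ and $G$ by $\Gamma G_Y^\circ$, we assume until the end of Section \ref{sec:haar} that \emph{$X$ is connected, $G=\Gamma G^\circ$, and $\Gamma x$ is dense}. By \eqref{eq:open} and Theorem \ref{th:BQ}(1), finite index subgroups of $\Gamma$ are ergodic on $X$. The point $x$ lies in no set $LZ$ with $Z\neq X$ closed and invariant. So Lemma \ref{lem:unstable} and Theorem \ref{th:BQ}(2) show that
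\begin{equation}\label{eq:dense}
\text{for every $\nu\in\mc N$, $\nu$-almost every point has a dense $\Gamma$-orbit.}
\end{equation}

A bounded family $(\varphi^t)_{t\in\Z}$ of measures, or of vectors in a unitary representation of $\Gamma$, is \emph{harmonic} if $\varphi^t=\sum_b\mu(b)g_b\varphi^{t-|b|}$ for all $t$. Stopping when $T_k$ first exceeds $n$ gives
\begin{equation}\label{eq:stop}
\varphi^t=\sum_b\sum_{0\le i<|b|}\mu(b)\,R_{n-i}*g_b\varphi^{t-n+i-|b|}.
\end{equation}
Fix $\nu^0\in\mc N$; our goal is to show that $\nu^0=\nu_X$. Along a subsequence $n_j$, all the limits $\nu^t=\lim_jmR_{n_j+t}*\delta_x$ exist, and they form a harmonic family in $\mc N$. By martingale convergence we get probability measures $\nu^t_\omega=\lim_k\gamma_k(\omega)\nu^{t-T_k(\omega)}$ with
\begin{equation}\label{eq:equiv}
\nu^t=\int\nu^t_\omega\,d\PP,\qquad \nu^t_\omega=\gamma_k(\omega)\,\nu^{t-T_k(\omega)}_{\theta^k\omega}.
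\end{equation}

\begin{lemma}\label{lem:hilbert}
The vectors of a harmonic family in a unitary representation are fixed by a finite index subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
We have
\[
\sum_b\mu(b)\|\varphi^t-g_b\varphi^{t-|b|}\|^2=\sum_b\mu(b)\|\varphi^{t-|b|}\|^2-\|\varphi^t\|^2 .
\]
The sums of the right side over intervals of $t$ are bounded, so the left side tends to $0$ as $t\to-\infty$. Hence $\varphi^t-g\varphi^{t-k}\to0$ for every $(g,k)\in\Delta$, and in particular for $(1,q)$. The harmonic family $\varphi^t-\varphi^{t-q}$ then vanishes by \eqref{eq:stop}. So the left side is periodic, and therefore zero. Thus $\varphi^t$ is fixed by every $g$ with $(g,k)\in\Delta$ for some $k\in q\Z$.
\end{proof}

\begin{lemma}\label{lem:atoms}
If $\mf l\ne\mf g$, then $\nu(Ly)=0$ for all $\nu\in\mc N$ and $y\in X$.
\end{lemma}

\begin{proof}
Since $\nu^0$ was arbitrary, suppose $\nu^0(Ly)>0$. The set $\Gamma Ly$ is a countable union of $L$-orbits, and $\Gamma$ preserves their Riemannian volume. Let $K$ be a compact neighbourhood of $1$ in $L$. The functions $\varphi^t(z)=\nu^t(Kz)$ on $\Gamma Ly$ are at most $1$ and have integral at most the volume of $K^{-1}$. So they form a harmonic family in $L^2(\Gamma Ly)$, with $\varphi^0\ne0$.

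By Lemma \ref{lem:hilbert} there are a point $z$ and a finite index subgroup $\Gamma'$ such that the sets $K\gamma z$, $\gamma\in\Gamma'$, all have the same positive mass. A maximal disjoint collection of them is finite, so $\Gamma'z$ lies in finitely many sets $K^{-1}K\gamma z$. These are compact and nowhere dense. Hence no point of $Kz$ has a dense orbit, contradicting \eqref{eq:dense}.
\end{proof}

Write $\mf g=W_0\oplus W_1\oplus\dots\oplus W_d$, where $W_0=\mf l$ and the other summands are nontrivial irreducible $H$-modules. From now on $w_i$ denotes the component in $W_i$ of $w\in\mf g$, and $gw$ means $\Ad(g)w$.

\begin{lemma}\label{lem:dimension}
Suppose $\mf l\neq\mf g$ and let $Q'\subset X$ be compact. There are $s,C>0$ such that for all $t\in\Z$ and $0<r<1$,
\[
\int\nu^t_\omega\otimes\nu^t_\omega\big\{(y,\exp(w)y):y\in Q',\ \|w_0\|\le1,\ \|w_i\|\le r\text{ for }i\ge1\big\}\,d\PP\le Cr^s .
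\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:unstable} to the diagonal $Z$ in $X\times X$, with the height function $(u(y)^2+u(y')^2)^{1/2}$. The set in question lies in the open set $O_r=O\cap\{\dist(\cdot,KZ)<Cr\}$, for a fixed relatively compact open set $O$ and a fixed compact set $K\subset L\times L$. Stopping as in \eqref{eq:stop},
\[
\int\nu^t_\omega\otimes\nu^t_\omega\,d\PP=\lim_{n\to\infty}\sum_b\sum_{0\le i<|b|}\mu(b)\,R_{n-i}*\big(g_b\nu^{t-n+i-|b|}\big)^{\otimes2}.
\]
Fix $b$. The measures $(g_b\nu)^{\otimes2}$, $\nu\in\mc N$, form a compact set. The height has bounded integral for them by \eqref{eq:height}, and they give no mass to the closed set $K'Z$ by Lemma \ref{lem:atoms}. So the mass they give to points which have large height or are close to $K'Z$ is uniformly small. By Lemma \ref{lem:unstable}, the $(b,i)$ term gives $O_r$ mass at most $\mu(b)Cr^s+o(1)$ as $n\to\infty$, with $C$ independent of $b$ and $t$. Since $\sum\mu(b)|b|<\infty$, dominated convergence finishes the proof.
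\end{proof}

\section{Exponential drift by rotating words}\label{sec:drift}

In this section $\mf l\neq\mf g$. Give each $W_i$ a Euclidean norm invariant under a maximal compact subgroup of $H$. Put $\|w\|=\max_i\|w_i\|$, and let $\|g\|_i$ be the operator norm on $W_i$, with $\|g\|_0=1$. For $i\ge1$ let $V_{i,\omega}=\xi(\omega)W_i^+$, and let $V_\omega=\bigoplus_{i\ge1}V_{i,\omega}$. By the Iwasawa decomposition, $\gamma_k(\omega)$ maps $V_{i,\theta^k\omega}$ conformally onto $V_{i,\omega}$.

The space $\bigoplus W_i^+$ is the part of positive weight in the subalgebra fixed by the unipotent radical of $P$. Hence $V_\omega$ is a subalgebra of ad-nilpotent elements. We regard it as a group under the Campbell--Hausdorff product; it acts on $X$ with discrete stabilizers. Let $\zeta^t(\omega,y)$ be the leafwise measure of $\nu^t_\omega$ at $y$ for this action \cite[Section 4]{BQ1}. It is a Radon measure on $V_\omega\subset\mf g$, defined up to a scalar, whose support contains $0$, and it depends measurably on $(\omega,y)$. Outside a null set it has two properties:
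\begin{itemize}
\item[(L1)] $\zeta^t(\omega,y)$ is the right translate of $\zeta^t(\omega,\exp(w)y)$ by $w\in V_\omega$;
\item[(L2)] $\zeta^t(\omega,y)=\gamma_k(\omega)_*\,\zeta^{t-T_k(\omega)}(\theta^k\omega,\gamma_k(\omega)^{-1}y)$, by \eqref{eq:equiv} and uniqueness.
\end{itemize}
The \emph{stabilizer} of $\zeta^t(\omega,y)$ is the closed subgroup of $V_\omega$ whose right translations preserve it up to a scalar.

\begin{proposition}\label{prop:drift}
For every $t$, almost every $\omega$ and $\nu^t_\omega$-almost every $y$, the stabilizer of $\zeta^t(\omega,y)$ is not discrete.
\end{proposition}

\begin{proof}
We may take $t=0$, and we write $\zeta=\zeta^0$. Let $\beta$ be the restriction of $\int\delta_\omega\otimes\nu^0_\omega\,d\PP$ to the set where the stabilizer is discrete, and suppose that it has mass $a>0$. Choose a compact set $Q'$ with $\nu(Q')\ge1-a/8$ for all $\nu\in\mc N$, and take $s$ from Lemma \ref{lem:dimension}. Let $\chi>0$ be smaller than the top Lyapunov exponents of $W_1,\dots,W_d$. Finally, let $\delta>0$ be small in terms of $a$, $s$, $\chi$ and the data.

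\smallskip\noindent\emph{Step 1: rotations.}
For $1\le k\le n$ put
\[
\omega'=(b_{k+1},\dots,b_n,b_1,\dots,b_k,b_{n+1},\dots),\qquad g=\gamma_k(\omega),\qquad g'=\gamma_{n-k}(\theta^k\omega).
\]
Then $\gamma_n(\omega)=gg'$ and $\gamma_n(\omega')=g'g$. Let $h=g'g(gg')^{-1}$ and $\Phi_{n,k}(\omega,y)=(\omega',hy)$. Since $T_n(\omega')=T_n(\omega)$, we get from \eqref{eq:equiv} and (L2) that, almost everywhere,
\begin{equation}\label{eq:rotate}
\nu^0_{\omega'}=h\nu^0_\omega,\qquad\zeta(\omega',hy)=h_*\zeta(\omega,y).
\end{equation}
In particular $\Phi_{n,k}$ preserves $\beta$.

By Lusin's theorem, choose a compact set $\mc K\subset\Omega\times X$, with complement of $\beta$-measure less than $\delta/100$, on which $\zeta$ and $V_\omega$ are continuous and on which (L1) and \eqref{eq:rotate} hold. We also arrange that, for some $\epsilon_0>0$, the stabilizers at points of $\mc K$ contain no nonzero element of norm at most $\epsilon_0$.

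Fix a large constant $D$ and a sequence $\epsilon_n\to0$. Call $(\omega,j)$ \emph{regular} if for each $i\ge1$ the conformal factor of $\gamma_j(\omega)$ on $V_{i,\theta^j\omega}$ is at least $\|\gamma_j(\omega)\|_i/D$. Call $n$ \emph{good} for $(\omega,y)$ if $(\omega,y)\in\mc K$, $|b_{n+1}|\le D$, and the following hold.
\begin{itemize}
\item[(G1)] For at least $3/4$ of the $k\le n$: the point $\Phi_{n,k}(\omega,y)$ lies in $\mc K$; the pairs $(\omega,k)$, $(\theta^k\omega,n-k)$, $(\omega',n-k)$ and $(\theta^{n-k}\omega',k)$ are regular; and
\[
\dist(gw,V_{i,\theta^{n-k}\omega'})\le\epsilon_n\|g\|_i\|w\|\qquad\text{for all }i\ge1,\ w\in W_i .
\]
\item[(G2)] For each $w\in\mf g$, at least $3/4$ of the $k\le n$ satisfy $\|gw_i\|\ge\|g\|_i\|w_i\|/D$ for all $i$.
\end{itemize}
If $D$ is large and $\epsilon_n\to0$ slowly enough, then
\begin{equation}\label{eq:good}
\beta\{n\text{ is not good}\}\le\delta\qquad\text{for all large }n.
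\end{equation}
Indeed, $\gamma_j(\omega)$ is independent of $\theta^j\omega$, so by (P2) regularity fails with small probability, uniformly in $j$. As $g=\gamma_k(\theta^{n-k}\omega')$, (P3) shows that the distance bound fails with small probability when $k$ is large. Markov's inequality and the invariance of $\beta$ then take care of (G1).

For (G2), fix a unit vector $f\in W_i$ and use $\|\gamma_kw_i\|\ge|\langle\gamma_k^{\mathsf T}f,w_i\rangle|$. By (P2) for the transposed matrices, almost surely $\inf_k\|\gamma_k^{\mathsf T}f\|/\|\gamma_k\|_i>0$. By Breiman's law of large numbers, almost surely all limits of the empirical measures of the lines $\R\gamma_k^{\mathsf T}f$ are stationary. By (P2) and compactness, stationary measures give uniformly small mass to thin neighbourhoods of hyperplanes. This gives (G2) for all $w$ at once, and proves \eqref{eq:good}.

\smallskip\noindent\emph{Step 2: finding close pairs.}
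Define norms on $\mf g$, depending on $\omega$, by
\[
|w|_n=\max_{i\ge0}\|\gamma_n(\omega)\|_i\,\|\gamma_n(\omega)^{-1}w_i\| .
\]
Then $\|w\|\le|w|_n$ and $|w|_{n+1}\le e^{C|b_{n+1}|}|w|_n$. Moreover $|[w,w']|_n\le C|w|_n|w'|_n$ uniformly in $n$ and $\omega$, because $\|\gamma\|_k\le C\|\gamma\|_i\|\gamma\|_j$ whenever $W_k$ is a quotient of $W_i\otimes W_j$. By the Campbell--Hausdorff formula, we can fix $\epsilon<\min(1,\epsilon_0/D^2)$ so small that
\begin{equation}\label{eq:BCH}
|\log(\exp(w')\exp(-w))|_n\le2|w'-w|_n\qquad\text{if }|w|_n,|w'|_n\le\epsilon .
\end{equation}
We claim that for all $n_0$ and $\eta>0$ there are $n\ge n_0$, $\omega$, $y$ and $w$ such that
\begin{equation}\label{eq:pair}
n\text{ is good for }(\omega,y)\text{ and }(\omega,\exp(w)y),\qquad\|w\|<\eta,\qquad|w|_n\le\epsilon<|w|_{n+1}.
\end{equation}

Suppose this fails for some $n_0$ and $\eta$, which we may take large and small respectively. For nearby points $y,y'$ in the projection of $\mc K$ to $X$, call the unique small $w$ with $y'=\exp(w)y$ their \emph{displacement}. Put $\delta'=4a^{-1}(\delta\sum\mu(b)|b|^2)^{1/2}$. For large $M$, let $\mc A$ be the set of $(\omega,y)\in\mc K$ such that
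\[
\sum_{\substack{n_0\le n<M\\ n\text{ not good}}}|b_{n+1}|\le\delta'M,\qquad\gamma_M(\omega)^{-1}y\in Q',\qquad\|\gamma_M(\omega)\|_i\ge e^{\chi M}\ \ (i\ge1).
\]
The first condition removes mass at most $a/4$, by \eqref{eq:good} and the Cauchy--Schwarz and Markov inequalities. The second removes at most $a/8$ by \eqref{eq:equiv}, and the third removes $o(1)$.

Partition the fibre of $\mc A$ over $\omega$ into pieces within which all displacements satisfy $\|w\|<\eta$ and $|w|_{n_0}\le\epsilon$. After discarding a small set of $\omega$, the number of pieces is at most a constant $C_2$ independent of $M$, and still $\beta(\mc A)\ge a/2$. Split the pieces further according to which $n\in[n_0,M)$ are good; there are at most $\sum_{j\le\delta'M}\binom Mj$ possibilities.

We now refine the pieces inductively so that at stage $n$ all displacements satisfy $|w|_n\le\epsilon$. If $n$ is good for a piece, no refinement is needed, because \eqref{eq:pair} fails. Otherwise, choose a base point in the piece and subdivide the $\epsilon$-ball of $|\cdot|_n$ around it. By \eqref{eq:BCH}, $e^{C|b_{n+1}|}$ parts suffice, with $C$ depending only on the data. At stage $M$ there are thus at most $C_2e^{\delta''M}$ pieces, where $\delta''\to0$ as $\delta\to0$.

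By Cauchy--Schwarz, the pairs in a common piece have mass at least $a^2e^{-\delta''M}/4C_2$ for $\int\nu^0_\omega\otimes\nu^0_\omega\,d\PP$. On the other hand, $\gamma_M(\omega)^{-1}$ carries them into the set in Lemma \ref{lem:dimension}, with $r=e^{-\chi M}$. By \eqref{eq:equiv} and the independence of $T_M$ and $\theta^M\omega$, their mass is at most $Ce^{-s\chi M}$. We chose $\delta$ so that $\delta''<s\chi$, so this is a contradiction for large $M$. The claim follows.

\smallskip\noindent\emph{Step 3: the drift.}
Take data as in \eqref{eq:pair} and put $z=\gamma_n(\omega)^{-1}w$. Choose $k$ which satisfies (G1) for both points and (G2) for $z$. By regularity, the conformal factors of $gg'$ and $g'g$ on $V_{i,\theta^n\omega}$ both lie between $D^{-2}\|g\|_i\|g'\|_i$ and $\|g\|_i\|g'\|_i$. So $h\colon V_\omega\to V_{\omega'}$ is $D^2$-bilipschitz, and $\|g\|_i\|g'\|_i\le D^2\|gg'\|_i$.

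For $i\ge1$, the vector $gz_i$ has norm at least $\|g\|_i\|z_i\|/D$ and lies within $\epsilon_n\|g\|_i\|z_i\|$ of $V_{i,\theta^{n-k}\omega'}$. The element $g'$ expands that space by at least $\|g'\|_i/D$. Since $hw=g'gz$, we obtain for large $n$
\[
\frac{\|gg'\|_i\|z_i\|}{2D^2}\le\|hw_i\|\le D^2\|gg'\|_i\|z_i\|,\qquad\dist(hw_i,V_{i,\omega'})\le\epsilon_nD^2\epsilon .
\]
Also $hw_0=w_0$ has norm less than $\eta$. Since $\epsilon e^{-CD}\le|w|_n\le\epsilon$, the norm $\|hw\|$ is at most $D^2\epsilon$ and is bounded below independently of $n$ and $\eta$.

Let $n_0\to\infty$ and $\eta\to0$, and pass to a subsequence. The points $(\omega,y)$ and $(\omega,\exp(w)y)$ converge to one point $\mathbf p\in\mc K$. Their images under $\Phi_{n,k}$ converge to points $(\omega_*,y_*)$ and $(\omega_*,\exp(w_*)y_*)$ of $\mc K$, where $w_*\in V_{\omega_*}$ and $0<\|w_*\|<\epsilon_0$. Extend the maps $h|_{V_\omega}$ to uniformly bilipschitz linear maps of $\mf g$, and let $h_\infty$ be a limit. By \eqref{eq:rotate} and continuity on $\mc K$,
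\[
\zeta(\omega_*,y_*)=(h_\infty)_*\zeta(\mathbf p)=\zeta(\omega_*,\exp(w_*)y_*).
\]
By (L1), $w_*$ lies in the stabilizer. This contradicts the choice of $\epsilon_0$.
\end{proof}

Let $U(t,\omega,y)$ be the identity component of the stabilizer. The following is the argument of \cite[Section 4]{BQ1}.

\begin{lemma}\label{lem:invariance}
For almost every $\omega$, almost every conditional measure of $\nu^t_\omega$ on a fibre of $y\mapsto U(t,\omega,y)$ is invariant under the corresponding group.
\end{lemma}

\begin{proof}
Make a Borel choice of a vector $w(U)$ in the Lie algebra of each connected subgroup $U$, and consider the flow $y\mapsto\exp\big(s\,w(U(t,\omega,y))\big)y$. Parametrize the leaf of $y$ by $V_\omega$, and put $U=U(t,\omega,y)$. By (L1), the group attached to $r\in V_\omega$ is $rUr^{-1}$. So the flow acts on each coset $rU$ by $ru\mapsto ru_su$, for a one-parameter subgroup $(u_s)$ of $U$. The conditional measures of $\zeta^t(\omega,y)$ on these cosets are Haar measures multiplied by a character of $U$. Hence the flow is defined almost everywhere and multiplies $\nu^t_\omega$ by $e^{s\phi(y)}$, where $\phi$ is flow invariant. The invariant sets $\{\phi>0\}$ and $\{\phi<0\}$ have finite measure, so they are null. Thus the flow preserves $\nu^t_\omega$, and it preserves each fibre. Now let $w(U)$ run through a basis.
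\end{proof}

\section{From unipotent invariance to Haar measure}\label{sec:haar}

We first show that harmonic families cannot live on the expanding part of a linear representation.

\begin{lemma}\label{lem:linear}
Let $W$ be a nontrivial irreducible $H$-module. Every harmonic family of probability measures on $W/\{\pm1\}$ is concentrated at $0$.
\end{lemma}

\begin{proof}
By \eqref{eq:stop}, it suffices to show that $\sup_wR_n\{g:A^{-1}\le\|gw\|\le A\}\to0$ for each $A>1$. Let $\chi$ be the top Lyapunov exponent, so that the matrices $M_b=e^{-\chi|b|/m}g_b$ have top exponent $0$. Let $\tau$ be the first $k$ with $T_k\ge n$. Then $R_n$ is the law of $e^{\chi n/m}M_{b_\tau}\cdots M_{b_1}$ on the event $T_\tau=n$.

For a large constant $B$ put $k=\lfloor n/m-B\sqrt n\rfloor$. With probability close to $1$ we have $k\le\tau\le k+2B\sqrt n$. Applying (P2) twice, the difference between $\log\|M_{b_\tau}\cdots M_{b_1}w\|$ and
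\[
\log\|w\|+\log\|M_{b_k}\cdots M_{b_1}\|+\log\|M_{b_\tau}\cdots M_{b_{k+1}}\|
\]
is bounded in probability on this event, uniformly in $w\ne0$. The last term is $o(\sqrt n)$ in probability, since the exponent is $0$. By (P4), the middle term divided by $\sqrt n$ tends to a nondegenerate Gaussian. So the probability of landing in an interval of length $2\log A$ tends to $0$, uniformly in $w$ and in the interval.
\end{proof}

We use Ratner's theorems \cite{Rat1,Rat2} in the following form. Let $U$ be a connected Ad-unipotent subgroup of $G$. Each orbit closure $\overline{Uy}$ is a finite volume orbit of a closed connected subgroup $F\supset U$, and the invariant probability measures on these orbits are exactly the ergodic $U$-invariant probability measures. As $U$ and $y$ vary, the groups $F$ fall into countably many conjugacy classes.

\begin{proof}[Proof of Theorem \ref{th:renewal}]
By Lemma \ref{lem:hilbert} and the ergodicity of finite index subgroups,
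\begin{equation}\label{eq:bounded}
\text{a harmonic family of measures bounded by $C\nu_X$ consists of multiples of $\nu_X$.}
\end{equation}

Suppose first that $\mf l=\mf g$. Then $\Gamma$ centralizes $G^\circ$, so the injectivity radius is $\Gamma$-invariant and hence constant. Convolving $(\nu^t)$ with a continuous probability density supported near the identity gives a harmonic family to which \eqref{eq:bounded} applies. Shrinking the support, we get $\nu^0=\nu_X$.

Now suppose $\mf l\ne\mf g$, and argue by induction on $\dim G$. Let $\alpha(t,\omega,y)$ be the homogeneous probability measure on the closure of the $U(t,\omega,y)$-orbit of $y$. By Lemma \ref{lem:invariance}, it is almost everywhere the ergodic component of $y$ for its conditional measure. Let $\eta^t$ be its law under $\int\delta_\omega\otimes\nu^t_\omega\,d\PP$. Then $\nu^t=\int\alpha\,d\eta^t(\alpha)$, and by (L2) the family $(\eta^t)$ is harmonic.

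Let $F=F(\alpha)$ be the identity component of the stabilizer of $\alpha$. It has dimension $k\ge1$ by Proposition \ref{prop:drift}. Let $\pm\mathbf v(\alpha)\in\bigwedge^k\mf g$ be the generator of the line $\bigwedge^k\mathrm{Lie}(F)$ whose Riemannian norm is the volume of the support of $\alpha$. The map $\mathbf v$ is $G$-equivariant. Applying Lemma \ref{lem:linear} to each nontrivial irreducible summand of $\bigwedge\mf g$, we see that $\Gamma$ fixes $\mathbf v(\alpha)$ for $\eta^t$-almost every $\alpha$. Thus $\Gamma$ normalizes $F$, and all $\Gamma$-translates of the support of $\alpha$ are $F$-orbits of the same volume. By \eqref{eq:dense}, for almost every $\alpha$ their union is dense.

We claim that $F$ is then normal. A compact subset of $F$ which maps injectively to $Fz$ also maps injectively at all points near $z$. So the volume of $Fz$ is lower semicontinuous in $z$, and \emph{every} $F$-orbit has finite volume. Let $F_1$ be the intersection of the $G^\circ$-conjugates of $F$. For $\ell\in\Lambda$, the set $\{g\in G^\circ:g\ell g^{-1}\in F\}$ is a closed analytic subset, so it is either $G^\circ$ or nowhere dense. By Baire's theorem there is $g\in G^\circ$ for which the lattice $F\cap g\Lambda g^{-1}$ of $F$ lies in $F_1$. It follows that $F/F_1$ is compact and that the $F_1$-orbits are closed \cite[Chapter I]{Rag}. The group $U$ which defines $\alpha$ has relatively compact, Ad-unipotent image in $G^\circ/F_1$, so this image is central. Hence $UF_1$ is a normal subgroup of $G^\circ$ contained in $F$, that is, $U\subset F_1$. Since $U$ has a dense orbit in the support of $\alpha$, we get $F_1=F$. As $G=\Gamma G^\circ$, the claim follows.

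Only countably many normal subgroups $F$ occur. So $\nu^t=\sum_F\nu^t_F$, where
\[
\nu^t_F=\int_{F(\alpha)=F}\alpha\,d\eta^t(\alpha)
\]
is a harmonic family of $F$-invariant measures. The quotient $G/F\Lambda$ has smaller dimension and satisfies our hypotheses, so by induction $\nu^t$ projects to its Haar measure. The projection of $\nu^t_F$ is therefore at most Haar measure, and $F$-invariance gives $\nu^t_F\le\nu_X$. By \eqref{eq:bounded}, each $\nu^0_F$ is a multiple of $\nu_X$. Hence $\nu^0=\nu_X$.
\end{proof}

\section{From loops to spheres in the general case}\label{sec:general}

We return to the hypotheses of Theorem \ref{th:general}. Write the identity component of $H$ as an almost direct product $H'K$ of connected groups, with $H'$ semisimple without compact factors and $K$ compact. We remove $K$ by passing to a bundle over $X$.

\begin{lemma}\label{lem:model}
For each $x\in X$ there are a finite index normal subgroup $N<\Gamma$, a connected finite volume homogeneous space $\widehat Y$ on which $N$ acts by translations, a point $\hat x\in\widehat Y$, and a proper analytic $N$-equivariant map $\pi\colon\widehat Y\to X$ with $\pi(\hat x)=x$, such that the following holds. Every finite index subgroup $N'<N$ has $\overline{N'\hat x}=\widehat Y$, and its Zariski closure in the adjoint representation is Zariski connected, semisimple and without compact factors.
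\end{lemma}

\begin{proof}
Let $X_0$ be the component of $x$ in $X$. A finite index subgroup $\Gamma_1$ preserves $X_0$ and has adjoint image in $H'K$. The preimage of this image in $H'\times K$ is a finitely generated linear group, so it is virtually torsion free. After shrinking $\Gamma_1$ we can thus write $\Ad\rho(\gamma)=h_\gamma k_\gamma$, where $\gamma\mapsto h_\gamma\in H'$ and $\gamma\mapsto k_\gamma\in K$ are homomorphisms. The first has Zariski dense image in $H'$.

Let $\widetilde G$ be the universal cover of $G^\circ$, on which $H$ acts by automorphisms. Let $g\in\widetilde G$, $k'\in K$ and $\gamma\in\Gamma_1$ act on $X_0\times K$ by
\[
g(y,k)=(k(g)y,k),\qquad k'(y,k)=(y,kk'^{-1}),\qquad\gamma(y,k)=(\gamma y,k_\gamma k).
\]
As transformations, $k'gk'^{-1}=k'(g)$ and $\gamma k'=k'\gamma$. Since $H'$ commutes with $K$, also $\gamma g\gamma^{-1}=h_\gamma(g)$. So the Lie group $(\widetilde G\rtimes K)\rtimes\Gamma_1$, with $\Gamma_1$ discrete, acts on $X_0\times K$. The action is transitive, has discrete stabilizers, and preserves the product of the Haar measures. The adjoint action of $\gamma$ is $h_\gamma\oplus\mathrm{id}$.

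By Theorem \ref{th:BQ}(1), the $\Gamma_1$-orbit closure of $\hat x=(x,1)$ is homogeneous of finite volume, so it has finitely many components. Let $\widehat Y$ be the component of $\hat x$, let $N<\Gamma_1$ be a finite index normal subgroup of $\Gamma$ preserving it, and let $\pi$ be the first projection. The density of $N'\hat x$ follows from \eqref{eq:open}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Take $N$ and $\pi$ from Lemma \ref{lem:model}, put $\nu_x=\pi_*\nu_{\widehat Y}$, and apply Proposition \ref{prop:structure} to $N$. Let $p_v$ and $m_v$ be the gcd and the mean of the lengths in $E_v$. Let $R^v_n=\lambda^{-n}\sum\delta_{\overline a}$, the sum being over the loops of length $n$ at $v$.

Fix $g\in\Gamma$. By Proposition \ref{prop:structure}(2) and (3), Theorem \ref{th:renewal} applies on $\widehat Y$ to the elements $g^{-1}\overline bg\in N$, with lengths $|b|/p_v$. Projecting by $\pi$ and translating by $g$, we get
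\[
R^v_n*\delta_{gx}\longrightarrow\frac{p_v}{m_v}\,g\nu_x\qquad\text{as }n\to\infty\text{ in }p_v\Z .
\]
By Proposition \ref{prop:structure}(1), up to an error which tends to $0$ in total variation,
\[
\lambda^{-n}\sum_{w\in S_n}\delta_{wx}=\sum_v\ \sum_{u\in P_v,\ u'\in Q_v}\lambda^{-|u|-|u'|}\ \overline u\,\big(R^v_{n-|u|-|u'|}*\delta_{\overline{u'}x}\big).
\]
Let $p$ be the least common multiple of the $p_v$, and let $n\to\infty$ in the class $r$ modulo $p$. The coefficients are summable and each $R^v_n$ has mass at most $1$. So the right side converges, together with its total mass, to
\[
\sum_v\frac{p_v}{m_v}\sum_{|u|+|u'|\equiv r\ (\mathrm{mod}\ p_v)}\lambda^{-|u|-|u'|}\ \overline{uu'}\,\nu_x .
\]
Dividing by the total mass $\lambda^{-n}\#S_n\ge1$ proves (1).

For (2), replace $(G,X)$ by $(G_Y,Y)$ from the start, which preserves the hypothesis on $H$. Then $X$ is connected, $\Gamma x$ is dense, and we must show that $\nu_x=\nu_X$. Finitely many translates of the closed set $\pi(\widehat Y)$ cover $X$. By Sard's theorem $\pi$ is a submersion somewhere, and by analyticity it is one almost everywhere. So $\nu_x$ is absolutely continuous, and it remains to see that $N$ is ergodic on $X$.

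Let $f\in L^\infty(X)$ be $N$-invariant. Write $\mf g=\mf g_0\oplus\mf w$, where $\mf g_0$ is the fixed space of $H'$ and $\mf w$ is its invariant complement. On each irreducible $H'K$-summand of $\mf w$, the group $N$ is unbounded and has determinant $1$. So the summand contains unit vectors $w_j\to w$ with $\gamma_jw_j\to0$ for some $\gamma_j\in N$. For $s\in\R$,
\[
\|\exp(sw_j)f-f\|_2=\|\exp(s\gamma_jw_j)f-f\|_2\to0,
\]
so $f$ is invariant under $\exp(\R w)$; this is Mautner's argument. The Lie algebra of the stabilizer of $f$ is invariant under $N$, hence under $H'K$, and so it contains $\mf w$.

Let $\phi$ be a smooth $K$-invariant probability density on $\mf g_0$ with small support, and put $f_\phi(y)=\int f(\exp(l)y)\phi(l)\,dl$. This function is $N$-invariant. Since $f$ is unchanged by a similar average over $\mf w$, it agrees almost everywhere with a smoothing of $f$ over $G$, so we may take it to be continuous. It takes finitely many values on the dense set $\Gamma x$, so it is constant. Shrinking the support of $\phi$ shows that $f$ is constant.
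\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The group $\Gamma$ is not virtually cyclic, so it is acylindrically hyperbolic. By \cite{BQ2,BQ3}, every infinite orbit is dense in the connected space $X$. Apply Theorem \ref{th:general}(2).
\end{proof}

\end{document}
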